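\documentclass[11pt,reqno,a4paper]{article}
\usepackage[margin=2.7cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\DeclareMathOperator{\Op}{Op}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\mA}{\mathcal A}
\newcommand{\mD}{\mathcal D}
\newcommand{\mK}{\mathcal K}
\newcommand{\mT}{\mathcal T}
\newcommand{\e}{\varepsilon}
\newcommand{\om}{\omega}
\newcommand{\lm}{\lambda}
\newcommand{\al}{\alpha}
\newcommand{\ph}{\varphi}
\newcommand{\vt}{\vartheta}
\newcommand{\pa}{\partial}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\be}{\mathbf e}
\newcommand{\bv}{\mathbf v}

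\title{\textbf{Gravity capillary standing waves for every frequency\\ in an interval}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{small}
\noindent\textbf{Abstract.}
We consider two-dimensional gravity-capillary waves on deep water. Because of small divisors, standing waves of small amplitude have so far been constructed only for Cantor-like sets of time frequencies. We prove that, when the surface tension lies outside a set of Hausdorff dimension zero, there is a smooth standing wave for \emph{every} frequency in an interval ending at the linear frequency. The proof is a Nash--Moser scheme that passes through the resonances. Each resonant mode is determined by a cubic equation, whose leading coefficient is computed by a nonlinear WKB expansion.
\emph{MSC2020:} 76B15, 76B45, 35B10, 37K55.
\end{small}

\tableofcontents

\section{Introduction}

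This paper is about standing waves on a two-dimensional ideal fluid of infinite depth, under gravity and surface tension. Alazard and Baldi \cite{AB} constructed such waves for almost every value $\kappa$ of the surface tension and for a Cantor-like set of time frequencies. Our main result (Theorem \ref{thm:main}) is that, for $\kappa$ outside a set of Hausdorff dimension zero, all the gaps of this set can be filled.

\medbreak\noindent\textbf{Small divisors.}
On a flat surface the mode $\cos jx$ oscillates with frequency $\sqrt{j+\kappa j^3}$. On a standing wave, with the period rescaled to $2\pi$, it has a Floquet exponent
\[
\theta_j\sim\rho_3\,j^{3/2}+\rho_1\,j^{1/2}+\dots,
\]
where $\rho_3,\rho_1,\dots$ depend on the wave. To invert the linearized equation one divides by $l-\theta_j$, $l\in\Z$. Since $\rho_3$ varies with the amplitude, the zeros of these divisors are dense. The usual Nash--Moser scheme removes a neighbourhood of each of them.

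\medbreak\noindent\textbf{Previous results.}
Standing gravity waves were constructed by Plotnikov and Toland \cite{PT} in finite depth, and by Iooss, Plotnikov and Toland \cite{IPT} in infinite depth. With surface tension, the formal expansion goes back to Concus \cite{Co} and existence is proved in \cite{AB}. There, at amplitude $\e$, a set of frequencies of relative measure $O(\e^{1/18})$ is removed. Later work concerns quasi-periodic waves. Standing ones were obtained by Berti and Montalto \cite{BM} and by Baldi, Berti, Haus and Montalto \cite{BBHM}, and travelling ones in \cite{BFM,FG,FMT}; see the survey \cite{Be}. All these theorems impose non-resonance conditions on the frequencies.

What happens in the gaps has been studied numerically. Wilkening and Yu \cite{WY} and Abassi and Wilkening \cite{AW} find imperfect bifurcations at the resonances, where a short secondary wave grows on top of the main one. Ficek and Maliborski \cite{FM} describe a similar tree of branches for the cubic wave equation. We know of no earlier existence theorem covering the gaps for gravity-capillary standing waves.

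\medbreak\noindent\textbf{Main result.}
Theorem \ref{thm:main} imposes no condition on the frequency. In the notation of \cite{AB}, it replaces the bound $|\mathcal G_\e|\ge1-C\e^{1/18}$ with the equality $\mathcal G_\e=[1,2]$. The solutions are of class $C^\infty$. We do not reach every $\kappa>0$, and the exceptional set is not explicit.

\smallskip
The mechanism can be seen on a single equation.

\smallskip\noindent\textbf{$\bullet$ Model problem:} \emph{solve $\delta z+cz^3=f$, where $f$ is very small.}
The linear approximation $z=f/\delta$ fails near $\delta=0$. But if $c\ne0$, there is a real root of size $O(|f/c|^{1/3})$ for every $\delta$. In our problem $z$ is the amplitude of a resonant mode and $\delta$ is its divisor. The forcing $f$ is smaller than any power of the wave number, so the cube root does no harm.

\smallskip
Three difficulties have to be overcome to use this observation.

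First, $c$ must be computed. It describes the self-interaction of a short wave riding on a wave that is not explicit. We compute it by a WKB expansion, in the spirit of Whitham's averaged Lagrangian \cite{Wh}.

Second, two modes may be resonant together. This has codimension two in the plane of surface tension and frequency, so it can be avoided for all frequencies by removing values of $\kappa$ only. The elimination of double resonances is familiar from Anderson localization \cite{BG}, and an iteration that runs through the resonances was introduced, for linear problems, by Eliasson \cite{El}.

Third, one frequency may meet infinitely many resonances, and each of them changes the dependence of the solution on the parameters. Non-degeneracy must therefore be propagated. We find a family of determinants that reproduces itself when a resonant mode is added (Lemma \ref{lem:closed}), and keep them away from zero by an inductive exclusion of parameters, reminiscent of \cite{BC}. The combination of a Lyapunov--Schmidt reduction with a Newton scheme goes back to Craig and Wayne \cite{CW}. The phase $jx+|j|^{1/2}\beta(t,x)$, and the $L^2$ theory of the associated operators, are taken from \cite{AB}.

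\medskip
Section \ref{sec:main} states the theorem and Section \ref{sec:prelim} fixes the notation. Section \ref{sec:bif} treats the bifurcation from rest. Section \ref{sec:lin} contains the high frequency analysis, and Section \ref{sec:inv} the inversion of the linearized operator between two resonances. Section \ref{sec:res} describes the passage through a resonance. In Section \ref{sec:NM} we run the iteration and estimate the exceptional set.

\section{The equation and main result}\label{sec:main}

The fluid occupies the region $y<\eta(t,x)$, and $\psi$ is the trace of the velocity potential on the surface. Let $G(\eta)\psi=(\phi_y-\eta_x\phi_x)|_{y=\eta}$ be the Dirichlet--Neumann operator, where $\phi$ is the bounded harmonic extension of $\psi$. Gravity is normalized to $1$.

\medbreak\noindent\textbf{Periodic solutions.}
Put $p=(\kappa,\om)$. After a rescaling of time, the waves of period $2\pi$ in space and $2\pi/\om$ in time are the solutions $u=(\eta,\psi)$ on $\T^2$ of
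\begin{equation}\label{F}
F(u,p):=\begin{pmatrix}
-\om\psi_t-\eta-\dfrac{\psi_x^2}2+\dfrac{(G(\eta)\psi+\eta_x\psi_x)^2}{2(1+\eta_x^2)}+\kappa\Big(\dfrac{\eta_x}{\sqrt{1+\eta_x^2}}\Big)_x\\[3mm]
\om\eta_t-G(\eta)\psi\end{pmatrix}=0 .
\end{equation}
Let $\la\cdot\ra$ be the mean over $\T^2$ and $\la f,g\ra=\la f\cdot g\ra$. Then $F$ is the gradient of the action
\[
\mA(u,p)=\Big\la\om\psi\eta_t-\tfrac12\psi G(\eta)\psi-\tfrac12\eta^2-\kappa\sqrt{1+\eta_x^2}\Big\ra .
\]
In particular the linearized operator $L=L(u,p):=F'(u,p)$ is symmetric.

\medbreak\noindent\textbf{Functional setting and symmetries.}
We write $\|\cdot\|_s$ for the norm of $H^s(\T^2)$. We work with pairs that are even in $x$, with $\eta$ even and $\psi$ odd in $t$. The map $F$ preserves this class.

\subsection{Main result}

Let $\bar\om=\sqrt{1+\kappa}$, $v_0=(\cos t\cos x,\,-\bar\om\sin t\cos x)$, and
\begin{equation}\label{om2}
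\bar\om_2=-\frac{\bar\om}{32}\Big(\frac{4(1+\kappa)}{1+4\kappa}-\frac{2(1+\kappa)}{1-2\kappa}+1+\frac{2+11\kappa}{2(1+\kappa)}\Big).
\end{equation}
This is the coefficient of the frequency-amplitude relation, see \cite[Section 4.3]{AB}.

\begin{theorem}\label{thm:main}
There is a set $\mathcal N\subset(0,\infty)$ of Hausdorff dimension zero with the following property. Let $\kappa\in(0,\infty)\setminus\mathcal N$ and $s\ge0$. Then $\bar\om_2$ is finite and nonzero, and there are $\e_0,C>0$ such that, for \textbf{every} $\e\in(0,\e_0]$, equation \eqref{F} with frequency
\begin{equation}\label{freq}
\om=\bar\om+\bar\om_2\e^2
\end{equation}
has a solution $u\in C^\infty(\T^2,\R^2)$, with the above parities, satisfying $\|u-\e v_0\|_s\le C\e^2$.
\end{theorem}

Some comments on the statement.
\begin{enumerate}
\item The frequencies \eqref{freq} fill an interval with endpoint $\bar\om$. For small amplitudes it contains all the frequencies considered in \cite{AB}, those removed there included.
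\item We do not claim that $u$ is unique, continuous in $\e$, or linearly stable.
\item The set $\mathcal N$ contains a countable set, the values of $\kappa$ of Liouville type (Lemma \ref{lem:K}), and the values removed in Section \ref{sec:dim}. We do not know if these exclusions are necessary.
\end{enumerate}

\section{Preliminaries}\label{sec:prelim}

\noindent\textbf{Notations.}
For $\al=(l,j)\in\Z^2$ put $|\al|=1+|l|+|j|$. Let $E_n$ be the space of trigonometric polynomials with frequencies $|\al|\le n$. For functions, and for sequences, we use the weighted norms
\[
|f|_{s,n}^2=\sum_\al(1+|\al|/n)^{2s}|f_\al|^2,\qquad |f|_{s,n}\simeq\|f\|_0+n^{-s}\|f\|_s .
\]
A map of $(u,p)$ is called \emph{tame} if it is smooth for $u$ small in a fixed Sobolev norm and satisfies tame estimates, together with all its derivatives. If $u$ is bounded in the norms $|\cdot|_{s,n}$, each derivative of a tame map is bounded in these norms by a fixed power of $n$, with a fixed loss in $s$.

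\medbreak\noindent\textbf{Constants.}
We fix an integer $m\ge12$ and a set $\mK$ of surface tensions with Diophantine exponent $\tau_*$, see \eqref{dioph}. We then choose
\begin{equation}\label{order}
C_0\ll A\ll\tau\ll M\ll s_1\ll s_0\ll\Lambda_0\ll J\ll1/\e ,
\end{equation}
each large in terms of the previous ones. In exponents,
\begin{itemize}
\item $c$ denotes absolute constants;
\item $C$ denotes constants depending only on $m$ and $\tau_*$;
\item $C',C_1,C_2$ may also depend on $C_0$, but not on $A$ or on the later constants.
\end{itemize}
The constants implied by $\lesssim$ and $O(\cdot)$ may depend on everything except $\e$, the point $\kappa\in\mK$, the functions and the frequencies involved.

\medbreak\noindent\textbf{The Dirichlet--Neumann operator.}
The operator $G=G(\eta)$ is symmetric, and \cite{La}
\begin{equation}\label{shape}
G'(\eta)[\tilde\eta]\psi=-G(B\tilde\eta)-(V\tilde\eta)_x,\qquad
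B=B(\eta,\psi)=\frac{G\psi+\eta_x\psi_x}{1+\eta_x^2},\quad V=\psi_x-B\eta_x .
\end{equation}
Moreover
\begin{equation}\label{RG}
G(\eta)=|D_x|+R_G(\eta),
\end{equation}
where $R_G$ is an integral operator whose kernel is a tame function of $\eta$; see \cite[Section 3]{AB} and \cite[Chapter 2]{BM}. (This follows from Cauchy's formula on the curve $w=e^{\eta-ix}$. Its kernel differs from the flat one by the small, smooth function $\pa_y\log\frac{w(y)-w(x)}{e^{-iy}-e^{-ix}}$.) In particular $F$ is tame.

\medbreak\noindent\textbf{Operators of type $(\frac12,\frac12)$.}
We use the following result of \cite[Section 12.1]{AB}.

\begin{lemma}\label{lem:AB}
Let $\beta$ be real and small in $H^3(\T)$, and let $\Op(b)e^{ijx}=b(x,j)e^{i(jx+|j|^{1/2}\beta(x))}$. Then $\Op(b)$ is bounded on $L^2(\T)$, with norm $\lesssim\sup_j\|b(\cdot,j)\|_{H^2}$. The operator $\Op(1)$ is invertible on $L^2(\T)$, with uniformly bounded inverse.
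\end{lemma}

\section{Bifurcation analysis}\label{sec:bif}

Let $\Theta=\{0,1,\frac12,\frac13,\dots\}$. Let $Z$ be the set of $\kappa>0$ at which $\bar\om_2$ has a zero or a pole, or
\begin{equation}\label{Z}
12+5\mathsf t+\frac{9\kappa}{4\bar\om\bar\om_2}=0\quad\text{for some }\mathsf t\in\Theta .
\end{equation}
Since $\kappa/(\bar\om\bar\om_2)$ is a nonconstant rational function, $Z$ is closed and countable. Given $\gamma_*>0$, $\tau_*>2$ and a compact interval in $(0,\infty)\setminus Z$, let $\mK$ be the set of $\kappa$ in this interval such that
\begin{equation}\label{dioph}
\big|l-\sqrt{j+\kappa j^3}/\bar\om\big|\ge\gamma_*(l+j)^{-\tau_*}\qquad\forall\,l\ge0,\ j\ge2 .
\end{equation}

\begin{lemma}\label{lem:K}
Countably many sets $\mK$ cover $(0,\infty)$ up to a set of Hausdorff dimension zero.
\end{lemma}

\begin{proof}
The function in \eqref{dioph} has a $\kappa$-derivative bounded away from zero on compact intervals. So it is smaller than $(l+j)^{-\tau_*}$ only on an interval of length $O((l+j)^{-\tau_*})$. Apart from a countable set, a point that is not covered lies in infinitely many of these intervals, for every $\tau_*$. Such points form a set of dimension at most $2/\tau_*$.
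\end{proof}

From now on $\kappa\in\mK$, and $\om$ is given by \eqref{freq}. The operator $L_0=L(0,\kappa,\bar\om)$ has kernel $\R v_0$. On $v_0^\perp$ it has an inverse that loses $C$ derivatives, by \eqref{dioph} and the formulas of \cite[Sections 4.1--4.2]{AB}. So the Lyapunov--Schmidt reduction can be done in formal power series. The bifurcation equation is odd in the amplitude $a$, by the symmetry $x\mapsto x+\pi$, and gives $\om=\bar\om+\bar\om_2a^2+O(a^4)$. Solving for $a$ in terms of $\e$ and truncating, we get a trigonometric polynomial
\begin{equation}\label{ubar}
\bar u=\e v_0+\e^2u_2+\dots+\e^Ju_J,\qquad F(\bar u,p)=O(\e^{J+1})\ \text{ in every }H^s .
\end{equation}

\begin{lemma}\label{lem:root}
Let $L=L(\bar u,p)$.

(i) If $\bar u\in E_n$ and $n^C\e\le1$, then $\|h\|_2\lesssim\e^{-2}\|Lh\|_0$ for $h\in E_n$.

(ii) Let $a,b$ be functionals with tame gradients vanishing at $u=0$, and put $a_2=\frac12a''(0)[v_0,v_0]$. There is $v=O(1/\e)$ such that $Lv=\nabla b(\bar u)+O(\e^J)$ in every $H^s$, and
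\begin{equation}\label{Groot}
\la\nabla a(\bar u),v\ra=-\frac{4a_2b_2}{\bar\om\bar\om_2}+O(\e).
\end{equation}
\end{lemma}

\begin{proof}
Let $\bv=\pa_\e\bar u=v_0+O(\e)$ and $\mathsf J(\eta,\psi)=(-\psi,\eta)$. Differentiating \eqref{ubar} gives
\[
L\bv=-2\bar\om_2\e^2\,\mathsf J\pa_tv_0+O(\e^3),\qquad \la L\bv,\bv\ra=-\bar\om\bar\om_2\e^2+O(\e^3).
\]
(i) Write $h=y\bv+h'$ with $y\in\R$ and $h'\perp v_0$. Inverting $L_0$ gives $\|h'\|_2\lesssim n^C(\|Lh\|_0+\e^2|y|+\e\|h'\|_2)$. Pairing $Lh$ with $\bv$ gives $\e^2|y|\lesssim\|Lh\|_0+\e^2\|h'\|_0$. The claim follows.

(ii) A truncated Neumann series inverts the compression of $L$ to $v_0^\perp$ up to $O(\e^J)$. Apply it to the projection of $\nabla b-yL\bv$, call the result $v'$, and put $v=y\bv+v'$. Choose $y$ so that $\la Lv-\nabla b,\bv\ra=0$. Since $\la\nabla b,\bv\ra=2\e b_2+O(\e^2)$, we find $y=-2b_2/(\bar\om\bar\om_2\e)+O(1)$ and $v'=O(\e)$.
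\end{proof}

\section{Linearized equation}\label{sec:lin}

In this section $u$ is any small smooth function, not necessarily a solution.

\subsection{High frequency solutions}

Let $D_t=\om\pa_t+V\pa_x$, $\mathsf a=1+D_tB$ and $\mathsf c=(1+\eta_x^2)^{-3/2}$. In terms of the good unknown $\varpi=\tilde\psi-B\tilde\eta$, the equation $L(\tilde\eta,\tilde\psi)=0$ reads (see \cite[Section 5]{AB})
\[
\om\tilde\eta_t+(V\tilde\eta)_x-G\varpi=0,\qquad D_t\varpi+\mathsf a\tilde\eta-\kappa(\mathsf c\tilde\eta_x)_x=0 .
\]
On large positive frequencies $G$ acts as $-i\pa_x$, by \eqref{RG}. With this replacement the first equation is solved by $\tilde\eta=\pa_xe^{iS}$, $\varpi=iD_te^{iS}$. The second becomes
\begin{equation}\label{eik}
(D_tS)^2-\kappa\mathsf cS_x^3=\mathsf aS_x+iD_t^2S-i\kappa\big((\mathsf cS_x^2)_x+\mathsf cS_xS_{xx}\big)-\kappa(\mathsf cS_{xx})_x .
\end{equation}
Let $\mathfrak l(t)$ be the mean in $x$ of $\sqrt{1+\eta_x^2}$. Define $X(t,x)$, odd in $x$, and $T(t)$, odd in $t$, by
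\begin{equation}\label{XT}
X_x=\frac{\sqrt{1+\eta_x^2}}{\mathfrak l},\qquad \Omega=\sqrt\kappa\,\mathfrak l^{-3/2},\qquad \rho_3=\frac{\la\Omega\ra}{\om},\qquad T'=\frac{\Omega}{\la\Omega\ra}.
\end{equation}

\begin{lemma}\label{lem:WKB}
Equation \eqref{eik} has a unique formal solution
\[
S=-\Big(\lm^3\rho_3+\sum_{n\le1}\lm^n\rho_n\Big)T+\lm^2X+\sum_{n\le1}\lm^n\beta_n
\]
with constants $\rho_n$ and periodic functions $\beta_n$ of zero mean. They are tame functions of $(u,p)$, and so are the gradients $\nabla\rho_n$, which vanish at $u=0$. The $\rho_n$ are real, and zero for even $n$. The function $\beta:=\beta_1$ is real, odd in $t$ and even in $x$. With $W=D_tX$,
\begin{equation}\label{rho1}
\beta_x=-\frac{2WX_x}{3\Omega},\qquad \rho_1=-\frac1{2\om}\Big\la\frac{W^2X_x}{\Omega}\Big\ra .
\end{equation}
\end{lemma}

\begin{proof}
Write $S=\sum\lm^nS_n$ and use the coordinates $(t,X)$, in which $D_t=\om\pa_t+W\pa_X$. The order $\lm^6$ holds because $\kappa\mathsf cX_x^3=\Omega^2$. The order $\lm^5$ is $2\Omega W+3\Omega^2\pa_XS_1=0$, which is solvable because $W$ is odd in $x$. For $i\ge2$ the order $\lm^{6-i}$ expresses
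\[
2\om\Omega\,\pa_tS_{3-i}+3\Omega^2\pa_XS_{2-i}
\]
in terms of $S_3,\dots,S_{4-i}$ and $\pa_XS_{3-i}$. The mean in $X$ determines $\rho_{3-i}$ and the rest of $\beta_{3-i}$. The equation then determines $\pa_XS_{2-i}$. For $i=2$ the right side of \eqref{eik} is odd in $x$, and the mean in $X$ of $2\om\Omega\pa_tS_1$ equals that of $W^2$. This gives \eqref{rho1}.

The equation is invariant under $S\mapsto-\overline{S(-t,-x)}$ and under $(t,\lm)\mapsto(-t,-\lm)$. Uniqueness then gives the symmetries. At $u=0$ the recursion has constant coefficients and the first variations of $V,\mathsf a,\mathsf c$ have zero mean, so $\nabla\rho_n(0)=0$.
\end{proof}

\begin{remark}\label{rem:height}
Suppose that $u$ is small in $H^c$ and bounded in the norms $|\cdot|_{s,n}$, for as many $s$ as needed. Step $i$ of the recursion involves at most three derivatives and products of terms from earlier steps $i_1,\dots,i_r$, with $i_1+\dots+i_r\le i$. By induction its result is $O(n^{c(2i-1)})$ in these norms. Likewise its derivatives in $(u,p)$ of order at most $m+1$, and their transposes, are $O(n^{Ci})$. Bounds of this type, with an exponent linear in $i$, survive sums, products, differentiation and inversion of elliptic series.

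Hence each series below is asymptotic to every order when $\lm\ge n^c$. When $\lm\ge n^C$, its truncations and their derivatives obey the bounds of the leading term.
\end{remark}

\subsection{Reduction to constant coefficients}

Put $\lm=\sqrt j$, truncate $S$ at the order $\lm^{-M}$, and define
\[
\theta_j=\sum_{-M\le n\le3}\lm^n\rho_n,\qquad Z_j=\frac1{ij}\big(\pa_xe^{iS},\ (iD_t+B\pa_x)e^{iS}\big).
\]
For $0\le j<j_0$, where $j_0$ is a large constant, we take instead $\theta_j=0$ and $Z_j=e^{i(jX+\lm\beta)}(1,B-i\sqrt\kappa\la j\ra^{1/2})$, with $\la j\ra=\sqrt{1+j^2}$.

A \emph{site} is a pair $\al=(l,j)$ with $l\in\Z$, $j\ge0$. Its \emph{divisor} is $d_\al=l-\theta_j$. Let $\ph_\al$ and $\ph_\al^*$ be the even parts in $x$ of
\[
\mathrm{Re}\big(e^{i(\theta_j-l)T}Z_j\big)\qquad\text{and}\qquad\om T'\,\mathsf J\,\mathrm{Im}\big(e^{i(\theta_j-l)T}Z_j\big).
\]
They are periodic and have the parities of Section \ref{sec:main}. Note that $|\al|\simeq\lm^3$ when $|d_\al|\le1$ and $|\al|$ is large. For real sequences $\xi$, put $\Phi\xi=\sum\xi_\al\ph_\al$, $\Phi_*\xi=\sum\xi_\al\ph_\al^*$ and $\mD=\mathrm{diag}(d_\al)$. Let $\mu=2\tau+2$.

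\begin{lemma}\label{lem:conj}
If $\|u\|_{s_1}$ is small, then $\Phi$ and $\Phi_*$ are invertible and $L\Phi=\Phi_*(\mD+R)$, where for all $s\ge0$
\begin{align*}
\|\Phi^{\pm1}\xi\|_s+\|\Phi_*^{\pm1}\xi\|_s&\lesssim\|\xi\|_{s+1}+\|u\|_{s+s_1}\|\xi\|_1,\\
\|R\xi\|_s&\lesssim\|\la j\ra^{-\mu}\xi\|_s+\|u\|_{s+s_1}\|\la j\ra^{-\mu}\xi\|_0 .
\end{align*}
\end{lemma}

\begin{proof}
Identify $\xi$ with the function $\sum_j\xi_j(T)\cos jX$, where $\xi_j=\sum_l\xi_{lj}e^{-ilT}$. The change of variables $(t,x)\mapsto(T,X)$ and the passage to $(\tilde\eta,\varpi)$ satisfy tame estimates with no loss. After them, with $H=\la D_X\ra^{1/2}$,
\[
\Phi\xi=\big(\mathrm{Re}\,\Op(b_1)\xi,\ \sqrt\kappa\,\mathrm{Im}\,\Op(b_2)H\xi\big).
\]
Here $b_1-1$ and $b_2-1$ are small in $C^3$, uniformly in $j$, because $u$ is small and $j_0$ is large. Let $\mathcal E$ be the map $H\xi\mapsto H\tilde\eta+i\varpi/\sqrt\kappa$.

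At each time $\mathcal E-\Op(1)$ is small on $L^2$. Indeed $\Op(b_i-1)$ is small on $L^2$ and on $H^1$ by Lemma \ref{lem:AB}, hence on $H^{1/2}$. Also $[\pa_X,\Op(1)]H^{-1}$ is small, so $[e^{iyD},\Op(1)]H^{-1}$ is bounded by a small multiple of $|y|$. Now $H$ is an average of the translations $e^{iyD}$ against a kernel whose product with $y$ is integrable. So $[H,\Op(1)]H^{-1}$ is small too. By Lemma \ref{lem:AB}, $\mathcal E$ is invertible on $L^2$.

An $r$-fold commutator of $\mathcal E$ with $\pa_T,\pa_X$ has the same form, with amplitudes $\sum_{i\le r}\lm^ib_{r,i}$ and $\|b_{r,i}\|_{C^3}\lesssim1+\|u\|_{r-i+s_1-2}$. Leibniz' rule (after mollification), Lemma \ref{lem:AB} and interpolation give
\[
\|\xi\|_s\lesssim\|\mathcal E\xi\|_s+\|\xi\|_{s-1/2}+\|u\|_{s+s_1}\|\xi\|_0 ,
\]
and the corresponding upper bound for $\mathcal E\xi$. The middle term is absorbed by interpolation. This proves the bounds for $\Phi^{\pm1}$. Those for $\Phi_*^{\pm1}$ follow, since $\Phi_*\xi=\om T'\mathsf J\Phi(-i\xi)$. Only space derivatives are lost.

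The only time derivative in $L$ is $\om\mathsf J\pa_t$. Hence $(L\Phi-\Phi_*\mD)\xi$ is the even part of $\mathrm{Re}\sum\xi_jr_j$, where $r_j=e^{i\theta_jT}LZ_j$. The function $r_j$ comes from the truncation of $S$, and from $|D_x|+i\pa_x$ and $R_G$ acting on functions with phase $jX+\lm\beta$. The $x$-derivative of this phase is at least $j/2$. Integrating by parts, and using $M\gg\tau$, we get $\|r_j\|_{C^{s+1}}\lesssim\la j\ra^{-\mu-2}(\la j\ra^s+\|u\|_{s+s_1})$. The bound for $R$ follows from the product estimate.
\end{proof}

\subsection{Self-interaction of a short wave}

Put $\vt_j=\lm^{-3}\theta_j=\rho_3+\lm^{-2}\rho_1+\dots$. By an \emph{observable} we mean one of the functionals $\rho_n$, $\vt_j$, $\pa_\kappa\mA$, $\pa_\om\mA$. For a site with small divisor, $\nu:=\frac12\la\ph_\al^*,\ph_\al\ra\simeq\lm$.

\begin{lemma}\label{lem:self}
There are smooth functions $Q,\rho_3^\flat,\rho_1^\flat$ of $(u,p)$, depending on $j$, and tame functions $\sigma_0,\sigma_1,\sigma_2$, independent of $j$, with the following properties. Put $(\pa_p\mA)^\flat=\pa_p\vt_j$.

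(i) Let $\|u\|_{s_0}$ be small, $k=|\al|$ large and $|d_\al|\lesssim k^{1-\tau}$. Put $\ph=\ph_\al/\sqrt{\nu\lm^3}$. There is $w$ with $|w|_{s,k}\lesssim k^c$ such that, up to errors $O(k^{c-\tau/2})$ (in $|\cdot|_{s,k}$, $s\le s_0/3$, for functions),
\begin{gather*}
L\ph=0,\qquad Lw+\tfrac12F''[\ph,\ph]=-\nabla\vt_j,\qquad\la F''[\ph,\ph],\ph\ra=0,\\
\tfrac1{24}\la F'''[\ph,\ph,\ph],\ph\ra+\tfrac14\la F''[\ph,\ph],w\ra=\tfrac12Q .
\end{gather*}
With the same error, $\la\nabla a,\ph\ra=\la\nabla a,w\ra=0$ for every observable $a$, and $\frac12a''[\ph,\ph]=-a^\flat$ for $a=\rho_3,\rho_1,\pa_p\mA$.

(ii) At $u=0$,
\begin{equation}\label{sigma}
(\sigma_0,\sigma_1,\sigma_2)=\frac{(12,\,8,\,17)}{16\,\om^2}.
\end{equation}
If $\|u\|_{s_0}$ is small, the differences $\rho_3^\flat-\sigma_0$, $\lm^{-2}\rho_1^\flat-\sigma_1$ and $Q-\sigma_2$ are $O(1/\lm)$.

(iii) Let $q\mapsto(U(q),p(q))$ be a polynomial family with $U(0)=\e v_0+O(\e^2)$ in $H^{s_0}$. Suppose that its coefficients are bounded by $K\ge n+1/\e$ in $|\cdot|_{s_0/10,n}$, and that $\lm\ge K^C$. Then the three differences in (ii), as functions of $q$, satisfy
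\begin{equation}\label{err}
\begin{gathered}
\pa_q^i=O(K^C/\lm)\ \ (i\le2)\quad\text{and}\quad\pa_q^3=O(K^C)\qquad\text{at }q=0,\\
\pa_q^i=O(\lm^C)\ \ (i\le4)\qquad\text{for }|q|\le K^{-C}.
\end{gathered}
\end{equation}
\end{lemma}

\begin{proof}
We compute with $\ph_\al=(\tilde\eta,\tilde\psi)$ and normalize at the end.

\emph{Step 1: harmonics.} A term of \emph{type} $(n_1,n_2)$ and \emph{order} $r$ is the product of $e^{in_1(\lm\beta-lT)+in_2jX}$ with a series in $\lm$, with tame coefficients, that starts at $\lm^r$. Thus $\tilde\eta$ and $\tilde\psi$ are sums of terms of types $(\pm1,\pm1)$, of orders $0$ and $1$. Series are truncated so that the errors are $O(k^{c-\tau})$, and we neglect errors of this size. In particular, whenever $\pa_t$ produces a factor $l$ we replace it with $\theta_j$.

If $n_2\neq0$, then $G$ acts as $-i\,\mathrm{sgn}(n_2)\pa_x$. If $n_2=0$, it commutes with $e^{-in_1lT}$ and we leave it as it is. By non-stationary phase, in $t$ if $n_1\ne0$ and in $x$ otherwise, only the type $(0,0)$ contributes to a mean, or to a pairing with a function bounded in $H^{s_1}$. This gives $\la F''[\ph,\ph],\ph\ra=\la\nabla a,\ph\ra=0$. Lemma \ref{lem:conj} gives $L\ph=0$.

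\emph{Step 2: variations.} Let $Y=G(\eta)\psi$, and let primes denote variations along $\ph_\al$. By \eqref{shape},
\[
Y'=G\varpi-(V\tilde\eta)_x,\qquad Y''=-G(\tilde\eta B_1)-(\tilde\eta V_1)_x,\qquad Y'''=G(\tilde\eta B_2)+(\tilde\eta V_2)_x .
\]
Here $Y'$, $B_1=B'+B(\eta,\varpi)$ and $V_1=V'+V(\eta,\varpi)$ have order $3$. The functions $B_2,V_2$ are combinations of quadratic terms of order $5$, and of $G$ or $\pa_x$ applied to quadratic terms of order $3$.

Let $f=\frac12F''[\ph_\al,\ph_\al]$. By \eqref{F}, its second component is $-\frac12Y''$, and its first is $\frac12BY''$ plus local quadratic terms of order $6$. Its types have $n_1,n_2\in\{0,\pm2\}$.

\emph{Step 3: the type $(0,0)$.} Differentiate $L\ph_\al=d_\al\ph_\al^*+O(k^{c-\tau})$ with respect to $(u,p)$ and pair with $\ph_\al$. Since $L$ is symmetric, $\frac12\la(\pa L)\ph_\al,\ph_\al\ra=-\nu\,\pa\theta_j$. For $\pa=\pa_p$ this is the formula for $(\pa_p\mA)^\flat$. For $\pa=\pa_u$ it shows that $f_{0,0}+\nu\nabla\theta_j=O(k^{c-\tau})$ in $H^{-s_1}$. This function is $O(k^c)$ in $H^{s_0-s_1}$, hence $O(k^{c-\tau/2})$ in $H^{s_0/3}$.

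\emph{Step 4: the other types.} We solve $Lw=-(f-f_{0,0})$.

For $n_2=\pm2$, the components of $f$ have orders $(6,5)$. On pairs of orders $(2,3)$, the leading matrix of $L$ has determinant $(8-n_1^2)\Omega^2\ne0$. So $w$ is found as a series of orders $(2,3)$, and it contributes a series of order $8$ to $\la f,w\ra$.

For the types $(\pm2,0)$, remove the factor $e^{\mp2ilT}$. What remains oscillates like $e^{\pm2i\lm\beta}$, so that $\pa_t$, $\pa_x$ and $G$ each cost a factor $\lm$. We have $f=f^1+f^2$, where $f^1$ is local, of order $6$, with zero second component, and $f^2=O(\lm^4)$ contains $G$ at most once. The operator $L$ becomes $N+L$, with $N=\mp2i\om\theta_jT'\mathsf J$ of size $\lm^3$. Here $L=O(\lm^2)$, and only its entry $(1,1)$ is larger than $O(\lm)$. We take the truncated series $w=-\sum_i(-N^{-1}L)^iN^{-1}f$.

Since $N^{-1}f^1$ has zero first component, the pairing of $f^1$ with itself is zero for $i=0$ and $O(\lm^{9-i}\cdot\lm^{-2})$ for $i\ge2$. The other pairings are $O(\lm^5)$, except that of $f^1$ with $f^2$ for $i=0$ and that of $f^1$ with itself for $i=1$. These two are sums of series of order $7$ and of terms
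\begin{equation}\label{nonlocal}
\lm^6\,\mathcal Y,\qquad\mathcal Y=\big\la b\,e^{-2i\lm\beta},\,G(b'e^{2i\lm\beta})\big\ra,
\end{equation}
where $b,b'$ are series of order $0$. As $w$ has no part of type $(0,0)$, we have $\la\nabla a,w\ra=0$.

\emph{Step 5: the expansions.} The quartic term $\la F'''[\ph_\al,\ph_\al,\ph_\al],\ph_\al\ra$ equals $-\la\varpi,Y'''\ra+3\la\tilde\eta B',Y''\ra$ plus local terms of order $8$. After moving the outer $G$ and $\pa_x$ of $Y'''$ onto $\varpi$, it is a series of order $8$ plus terms \eqref{nonlocal}. Dividing by $(\nu\lm^3)^2\simeq\lm^8$, we define $Q$ and obtain
\begin{equation}\label{Qexp}
Q=(\text{series of order }0)+\sum\lm^{-2}\mathcal Y+O(\lm^{-3}).
\end{equation}
The factors $e^{ilT}$ and $e^{ijX}$ have cancelled. So each derivative of the last term with respect to $(u,p)$ costs at most a factor $\lm$.

By \eqref{XT}, $\rho_3''$ is a series of order $4$. In \eqref{rho1} the first variations of $W$ and $X_x$ have order at most $3$. Their second variations are paired with smooth functions, onto which we move $\pa_t$, $\pa_x^{\pm1}$ and $G$, and then have order at most $5$. So $\rho_1''$ is a series of order $6$. This defines $\rho_3^\flat$ and $\rho_1^\flat$ as series of orders $0$ and $2$. Let $\sigma_0,\sigma_1,\sigma_2$ be the leading coefficients of $\rho_3^\flat,\rho_1^\flat,Q$. Since $\mathcal Y=O(\lm)$, the differences in (ii) are $O(1/\lm)$.

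\emph{Step 6: proof of (iii).} By Remark \ref{rem:height} and \eqref{Qexp}, it is enough to show that $\pa_q^i\mathcal Y(0)$ is $O(K^C\lm)$ for $i\le2$ and $O(K^C\lm^2)$ for $i=3$. Differentiating the phases produces $\lm^r$, $r\le i$, times an $r$-fold commutator of $G$ (or of a derivative of $R_G$) with $q$-derivatives of $\beta$. The terms with $r\le1$ are $O(K^C\lm)$.

For $r\ge2$ the commutator has a smooth kernel, because the kernel of $|D_x|$ is a multiple of $\sin^{-2}\frac{x-y}2$. This kernel is $O(K^C|\sin t|)$ in $C^2$, because $\beta$ is odd in $t$. By \eqref{rho1}, $\beta_x/\sin t$ is a nonzero multiple of $\e\sin x$, up to $O(\e^2)$ in $C^1$. Van der Corput's lemma, in $x$ and in $y$, therefore gains a factor $(\lm\e|\sin t|)^{-1}$. So these terms are $O(K^C\lm^{r-1})$.

\emph{Step 7: the values at $u=0$.} To leading order, $\ph_\al=(\cos lt,-\sqrt\kappa\lm\sin lt)\cos jx$ and
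\[
\nu\lm^3=\frac{\om\sqrt\kappa\,j^2}4,\qquad\tfrac12\rho_3''=-\frac{3\sqrt\kappa\,j^2}{16\,\om},\qquad\tfrac12\rho_1''=-\frac{\la\tilde\psi_x^2\ra}{2\om\sqrt\kappa}=-\frac{\sqrt\kappa\,j^3}{8\om}.
\]
This gives $\sigma_0$ and $\sigma_1$. Gravity does not enter the leading order of $Q$. So we may drop it and scale to $j=l=\kappa=\om=1$, at the price of a factor $\kappa j^4$. The quartic part of $\mA$ at $\ph_\al$ is then
\[
-\tfrac12\la\tilde\eta^2\tilde\psi_{xx}|D_x|\tilde\psi\ra-\tfrac12\big\la\tilde\eta|D_x|\tilde\psi,|D_x|(\tilde\eta|D_x|\tilde\psi)\big\ra+\tfrac18\la\tilde\eta_x^4\ra=\tfrac3{128}-\tfrac1{64}+\tfrac9{512}=\tfrac{13}{512}.
\]
Also $f=(\frac14(1-\cos2t)\cos2x,\,0)$, and the first component of $w$ is $(\frac1{16}-\frac18\cos2t)\cos2x$. Thus $\frac12\la f,w\ra=\frac4{512}$, and $\sigma_2=2\cdot\frac{17}{512}\kappa j^4/(\nu\lm^3)^2=17/(16\om^2)$.
\end{proof}

Put $\varsigma=\sigma_2-\sigma_0$. What matters in \eqref{sigma} is that, for small $u$,
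\begin{equation}\label{key}
\varsigma\approx\frac5{16\om^2}\ne0,\qquad\varsigma-\sigma_1\approx-\frac3{16\om^2}\ne0 .
\end{equation}

\section{Inversion of the linearized operator}\label{sec:inv}

Between two resonances the iteration stays very close to a fixed function, and at most one Fourier coefficient has to be treated separately. We call such a regime a zone.

Let $\chi$ be zero or an $L^2$-normalized vector of the real Fourier basis. Put $Ph=\la h,\chi\ra\chi$ and $L_\chi=(I-P)L+P$.

\begin{definition}\label{def:zone}
A \emph{zone} at the parameter $p$ is given by a centre $u_0$, an integer $k$ (its size), a vector $\chi$ of frequency $O(k)$ and a number $K_0$, such that at $u_0$
\begin{align}
\|h\|_2&\le K_0\|L_\chi h\|_0&&\forall\,h\in E_{k^2},\label{Z1}\\
|d_\al|&\ge|\al|^{-C_0}&&\text{for }k<|\al|\le k^A.\label{Z2}
\end{align}
A \emph{state of level} $N\ge k^2$ in this zone is a smooth function $u$ with
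\[
\|u-u_0\|_{s_0}\le k^{-\tau},\qquad\|F(u)\|_{s_0}\le N^{-\tau},\qquad|d_\al(u)|\ge\tfrac12|\al|^{-\tau}\ \text{ for }k<|\al|\le N .
\]
\end{definition}

The \emph{initial zone} is given by
\[
u_0=\bar u,\qquad k=k_0:=\lfloor\e^{-1/(A(\tau_*+2))}\rfloor,\qquad\chi=0,\qquad K_0=\e^{-3}.
\]
Here \eqref{Z1} is Lemma \ref{lem:root}(i). If $|d_\al|\le1$ and $k_0<|\al|\le k_0^A$, then $d_\al$ differs from the expression in \eqref{dioph} by $O(\e|\al|+|\al|^{-M/4})=O(|\al|^{-\tau_*-1})$. This gives \eqref{Z2}.

The only other zones we consider are the \emph{resonant zones} produced recursively by Proposition \ref{prop:new}. They have $\chi\ne0$ and $K_0=k^{C_1}$, with $C_1>2C_0$ large. The centre of each is a state of an earlier zone, of size at most $k^{1/A}$. Therefore every state is $\e v_0+O(\e^2)$ in $H^{s_0}$.

We put $K=K_0^3$. By \eqref{order}, every power $K^C$ is at most $k^{\tau/10}$. In a resonant zone it is at most $k^{A/10}$, and $K\ge1/\e$. In particular \eqref{Z1} and \eqref{Z2} hold, up to a factor $2$, at every state.

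\medskip
Let $u$ be a state of level $N$. Define $\tilde\mD=\mathrm{diag}(\tilde d_\al)$ by replacing $d_\al$ with $1$ when $|\al|>N$ and $|d_\al|<1$. Put $\tilde L=\Phi_*(\tilde\mD+R)\Phi^{-1}$ and $\tilde L_\chi=(I-P)\tilde L+P$.

\begin{lemma}\label{lem:inv}
The operator $\tilde L_\chi$ has an inverse $\mT$ on smooth functions. For $s\le s_0/2$,
\begin{align}
|\mT f|_{s,k}&\le K|f|_{s+4\tau,k},\qquad|(L-\tilde L)h|_{s,k}\le KN^{-\tau}|h|_{s+3\tau,k},\label{T}\\
|h|_{s,k}&\le K|L_\chi h|_{s+4\tau,k}+K^2N^{-\tau}|h|_{s+7\tau,k}.\label{apriori}
\end{align}
If $u\in E_n$ with $k\le n\le\sqrt N$, then for all $s,r$, and $n$ large depending on them,
\begin{equation}\label{Tn}
|\mT f|_{s,n}\lesssim n^{c\tau}|f|_{s+5\tau,n},\qquad|(L-\tilde L)h|_{s,n}\lesssim n^{c-r}|h|_{s+r+2,n}.
\end{equation}
\end{lemma}

\begin{proof}
Let either $n=k$ and $s\le s_0-s_1$, or $u\in E_n$ and $s$ arbitrary. In both cases $\|u\|_{s+s_1}\lesssim n^s$. So Lemma \ref{lem:conj} holds in the norms $|\cdot|_{s,n}$, without the terms in $u$ and with a factor $n$ in the first line. The bounds for $L-\tilde L$ follow, because $\mD-\tilde\mD$ is bounded and supported on $|\al|>N\ge n^2$.

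Either $|\tilde d_\al|\gtrsim|\al|$ or $|\al|\lesssim\la j\ra^{3/2}$. Hence
\begin{equation}\label{gain}
\la j\ra^{-\mu}|\tilde d_\al|^{-1}\lesssim|\al|^{-1}\qquad\text{for }|\al|>k .
\end{equation}
Let $\xi=\Phi^{-1}h$, and let $y$ be the restriction of $\tilde\mD\xi$ to $|\al|>n$. By \eqref{gain},
\[
|y|_{s,n}\lesssim|\Phi_*^{-1}\tilde Lh|_{s,n}+\|\xi\|_0+n^{-1}|y|_{s,n},
\]
and the last term is absorbed. For $|\al|>n$ we have $|\tilde d_\al|^{-1}\lesssim K_*(|\al|/n)^{2\tau}$, with $K_*=K_0$ in the first case (use \eqref{Z2} for $|\al|\le k^2$) and $K_*=n^\tau$ in the second. Also $(\tilde L_\chi-\tilde L)h$ is a multiple of $\chi$ of size $O(k^c\|h\|_2)$. Therefore
\begin{equation}\label{hypo}
|h|_{s,n}\lesssim K_*n^c\big(|\tilde L_\chi h|_{s+2\tau+2,n}+\|h\|_2\big).
\end{equation}
Applying \eqref{Z1} to the projection of $h$ on $E_{k^2}$ gives
\[
\|h\|_2\lesssim K_0\|\tilde L_\chi h\|_0+K_0k^{c-\tau}|h|_{\tau,k}.
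\]
We estimate the last term by \eqref{hypo} and absorb $\|h\|_2$. Then \eqref{hypo} gives the bounds stated for $\mT$, as a priori estimates. In particular $\tilde L_\chi$ is injective.

Let $\mD'$ be $\tilde\mD$ with the entries $|\al|\le k$ replaced by $1$. By \eqref{gain}, $\Phi_*^{-1}\tilde L_\chi\Phi\mD'^{-1}$ is the identity plus an operator that gains one derivative. By the Fredholm alternative it is onto, and it has smooth solutions for smooth data. Finally \eqref{apriori} follows from $h=\mT\tilde L_\chi h$.
\end{proof}

\subsection{Dependence on the parameters}

At a state $u$ put $\be=\mT\chi$ and, for observables $a,b$,
\[
\mathsf v_b=\mT(I-P)\nabla b,\qquad\Gamma(a,b)=\la\nabla a,\mathsf v_b\ra .
\]
Let $q=(p'-p,z)\in\R^3$; in the initial zone $z$ is omitted. Solve
\[
(I-P)\big(F(U,p')-F(u,p)\big)=0,\qquad\la U-u,\chi\ra=z
\]
order by order in $q$, with $\mT$ in place of $L_\chi^{-1}$, up to degree $m$. This defines a polynomial $U(q)$ with $U(0)=u$. In the same way, solving $L_\chi(U,p')\be=\chi$ and $L_\chi(U,p')\mathsf v_b=(I-P)\nabla b(U,p')$ defines polynomials $\be(q)$ and $\mathsf v_b(q)$. The \emph{reduced equation} is
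\[
g(q)=\la F(U(q),p'),\chi\ra .
\]
By \eqref{T}, all coefficients are $O(K^C)$ in $|\cdot|_{s_0/3,k}$. Here $b$ is one of $\rho_3,\rho_1,\pa_p\mA$, or a tail of the series $\theta_j$ divided by its leading power of $\lm$, with $\lm\ge k^{A/4}$; see Remark \ref{rem:height}.

\begin{lemma}\label{lem:taylor}
Let $u,u'$ be states of level $N$ at $p,p'$, in zones with the same $k$ and $\chi$. Suppose that $\|u'-u\|_0+|p'-p|\le K^{-C}$, and put $z=\la u'-u,\chi\ra$. Then
\[
|u'-U(q)|_{s_0/10,k}\le K^C(|q|^{m+1}+N^{-\tau}).
\]
The functions $\be,\mathsf v_b$ of the state $u'$ differ from $\be(q),\mathsf v_b(q)$ by the same amount.

If moreover $u,u'\in E_n$, $k\le n\le\sqrt N$, and $\|(I-P)F\|_0\le n^{-\Lambda}$ at both, with $\Lambda\ge\Lambda_0$, then $N^{-\tau}$ may be replaced by $O(n^{-\Lambda/2})$ in the estimate for $u'$.
\end{lemma}

\begin{proof}
Apply \eqref{apriori} to $h=u'-u$ with $s=s_0/4$:
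\[
|h|_{s,k}\le K^c\big(|q|+N^{-\tau}+|h|_{s+4\tau+c,k}^2\big).
\]
Since $h$ is bounded in $H^{s_0}$, interpolation gives $|h|_{s+4\tau+c,k}^2\lesssim|h|_{s,k}^{3/2}$ and $|h|_{s,k}\lesssim\|h\|_0^{1/2}$. So the quadratic term is absorbed. Now let $U_i$ be the part of $U$ of degree at most $i$. Applying \eqref{apriori} to $u'-U_i(q)$ for $i=1,\dots,m$ gives the bound $K^C(|q|^{i+1}+N^{-\tau})$, with a loss of $5\tau$ derivatives at each step.

The polynomials $\be(q),\mathsf v_b(q)$ then solve their equations at $u'$ with the stated error, and we apply \eqref{apriori} at $u'$. Under the last assumption, $(I-P)F=O(n^{-\Lambda/2})$ in $H^{s_0}$ by interpolation, and the errors due to $L-\tilde L$ are $O(n^{-\infty})$ by \eqref{Tn}.
\end{proof}

\section{Passage through a resonance}\label{sec:res}

An \emph{exit} from a zone of size $k$ is a pair $(u,\al)$ such that $k':=|\al|>k^A$, $u$ is a state of level $k'-1$, and $|d_\al(u)|\le k'^{-\tau}$. At an exit $\lm\simeq k'^{1/3}$.

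\subsection{Non-degeneracy conditions}

A \emph{test} consists of two lists $a,b$ of $r$ observables, or linear combinations of observables, and an $r\times r$ matrix $\mathsf M(u,p)$. Its determinant at a state is
\[
\Delta=\det\begin{pmatrix}\mathsf M-\Gamma(a,b)&\la\nabla a,\be\ra\\ \la\nabla b,\be\ra&\la L\be,\be\ra\end{pmatrix}.
\]
In the initial zone the last row and column are omitted, and an empty determinant is $1$. Inserting $U(q),\be(q),\mathsf v_b(q)$ defines a function $\Delta(q)$. The \emph{basic tests} are
\begin{align*}
\mathsf O&:\quad r=0;\\
\mathsf B&:\quad a=(\rho_3,\rho_1),\quad b=(\pa_\kappa\mA,\pa_\om\mA),\quad\mathsf M=\pa_pa;\\
\mathsf C_{\mathsf t}&:\quad a=b=\rho_3,\quad\mathsf M=\sigma_0+\mathsf t\varsigma\qquad(\mathsf t\in\Theta).
\end{align*}
The test $\mathsf O$ checks that the root of the reduced equation is simple. The test $\mathsf B$ checks that $\rho_3,\rho_1$ vary independently with $p$. The test $\mathsf C_1$ gives the cubic coefficient of a very short wave. The other $\mathsf C_{\mathsf t}$ are needed to close the family.

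Given a site $\al=(l,j)$, the \emph{extension} $\mathsf X^\al$ of a basic test $\mathsf X=(a,b,\mathsf M)$ has the lists $(a,\vt_j)$, $(b,\vt_j)$ and the matrix $\left(\begin{smallmatrix}\mathsf M&a^\flat\\ b^\flat&Q\end{smallmatrix}\right)$. Let $\mathsf B'$ be the test $\mathsf B$ with $\rho_1$ replaced by $\lm^2(\vt_j-\rho_3)$. The \emph{tests of $\al$} are the basic tests, their extensions, and $\mathsf B'$.

\begin{lemma}\label{lem:closed}
At an exit $(u,\al)$ we have, up to errors,
\begin{align*}
\Delta(\mathsf O^\al)&=\Delta(\mathsf C_1),&\Delta(\mathsf C_{\mathsf t}^\al)&=(1+\mathsf t)\,\varsigma\,\Delta(\mathsf C_{\mathsf t/(1+\mathsf t)}),\\
\Delta(\mathsf B')&=\Delta(\mathsf B),&\Delta(\mathsf B^\al)&=(\varsigma-\sigma_1)\,\Delta(\mathsf B).
\end{align*}
In a resonant zone the errors, as functions of $q$, satisfy \eqref{err}, uniformly in $\mathsf t$. In the initial zone, $|\Delta|\gtrsim1$ for all tests of $\al$.
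\end{lemma}

\begin{proof}
We use $\vt_j=\rho_3+\lm^{-2}\rho_1+O(\lm^{-4})$, Lemma \ref{lem:self}, and the bilinearity of $\Gamma$. The formulas for $\mathsf O^\al$ and $\mathsf B'$ are immediate.

For $\mathsf C_{\mathsf t}^\al$, subtract the first row and column from the second. The second row and column become $(-\mathsf t\varsigma,(1+\mathsf t)\varsigma,0)$, up to errors. Eliminating them changes $\sigma_0+\mathsf t\varsigma$ into $\sigma_0+\frac{\mathsf t}{1+\mathsf t}\varsigma$.

For $\mathsf B^\al$, subtract from the third row the first row and $\lm^{-2}$ times the second. Its diagonal entry becomes $\sigma_2-\sigma_0-\sigma_1$ up to an error, and its other entries are $O(\lm^{-4})$. The only large entry of the matrix is $\rho_1^\flat=O(\lm^2)$. Expand along the third row.

In the initial zone, \eqref{apriori} shows that $\mathsf v_b$ is within $O(\e)$ of the function $v$ of Lemma \ref{lem:root}(ii). So $\Gamma$ is given by \eqref{Groot}. It is bounded, and the errors are $O(1/\lm)$. The numbers $a_2$ for $a=\rho_3,\rho_1,\pa_\kappa\mA,\pa_\om\mA$ are, up to $O(\e^2)$,
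\[
-\frac{3\sqrt\kappa}{16\,\bar\om},\qquad-\frac{\bar\om}{8\sqrt\kappa},\qquad-\frac18,\qquad\frac{\bar\om}4 .
\]
At $u=0$ we have $\rho_3=\sqrt\kappa/\om$ and $\rho_1=0$. Hence, up to $O(\e)$,
\[
\Delta(\mathsf B)=-\frac1{16\kappa\bar\om^2\bar\om_2},\qquad\Delta(\mathsf C_{\mathsf t})=\frac1{16\bar\om^2}\Big(12+5\mathsf t+\frac{9\kappa}{4\bar\om\bar\om_2}\Big).
\]
These are bounded away from zero, since $\mK\cap Z=\emptyset$. We conclude by \eqref{key}.
\end{proof}

\begin{definition}
An exit $(u,\al)$ from a zone of size $k$ is \emph{good} if the following hold.
\begin{itemize}
\item[(G1)] $|d_{\al'}(u)|\ge\max(k',|\al'|)^{-C_0}$ for every site $\al'\ne\al$ with $k^A<|\al'|\le k'^A$.
\item[(G2)] $|\Delta|\ge k'^{-C_0}$ for the tests of $\al$ that have no parameter $\mathsf t$ or have $\mathsf t=0$, and $|\Delta|\ge k'^{-mC_0}$ for those with $\mathsf t\ge k'^{-C_0-2}$.
\end{itemize}
\end{definition}

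In the initial zone (G2) always holds. In any zone the determinants are at most $k'$, and they are affine in $\mathsf t$ with slope at most $k'$. So (G2) gives $|\Delta|\ge k'^{-mC_0}$ for \emph{all} tests of $\al$.

\subsection{The new zone}

\begin{proposition}\label{prop:new}
Let $(u,\al)$ be a good exit. There is a basis vector $\chi'$ of frequency $O(k')$, with $|\la\ph_\al,\chi'\ra|\gtrsim1/k'$, such that $u,k',\chi'$ and $K_0'=k'^{C_1}$ define a zone.

Moreover, for each observable $b$ there is $v_b$ with $|v_b|_{s_0/3,k'}\le K_0'$ and $|Lv_b-\nabla b|_{s_0/3,k'}\le K_0'k'^{-\tau}$. With $\Gamma_0(a,b)=\la\nabla a,v_b\ra$, every test of $\al$ satisfies
\begin{equation}\label{Delta0}
|\Delta_0|\ge1/K_0',\qquad\text{where }\Delta_0:=\det\big(\mathsf M-\Gamma_0(a,b)\big).
\end{equation}
\end{proposition}

\begin{proof}
The symbols $k,K,P,\mT,\be$ refer to the old zone. Note that $K\le k'^C$ in all cases, so that the exponents below do not grow from one zone to the next.

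\emph{Step 1: low frequency data.} Put
\[
\mT^\sharp f=\mT(I-P)f+\frac{\la f,\be\ra}{\la L\be,\be\ra}\,\be ,
\]
and $\mT^\sharp=\mT$ in the initial zone. The denominator is $\Delta(\mathsf O)$. Up to the errors in \eqref{T}, $L\be$ and $L\mT^\sharp f-f$ are multiples of $\chi$. The latter is also orthogonal to $\be$, by the symmetry of $L$, while $\la\be,\chi\ra=1$. Hence
\begin{equation}\label{sharp}
|\mT^\sharp f|_{s,k}+k'^\tau|L\mT^\sharp f-f|_{s,k}\le k'^{C'}|f|_{s+8\tau,k}\qquad(s\le s_0/3).
\end{equation}
Take $v_b=\mT^\sharp\nabla b$. Schur's formula gives $\Delta_0=\Delta/\Delta(\mathsf O)$, and \eqref{Delta0} follows.

\emph{Step 2: data in $E_{k'^2}$.} Let $f\in E_{k'^2}$, $\|f\|_0=1$. Define $\hat\mD$ by replacing with $1$ the divisor of $\al$, and the divisors smaller than $1$ with $|\al'|>k'^3$. Let $\Pi$ be the restriction to $|\al'|>k$. On these sites $\hat\mD$ satisfies \eqref{gain}, and $\hat\mD^{-1}=O(k'^{3C_0})$, by \eqref{Z2} and (G1). So
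\[
y+\Pi R\hat\mD^{-1}y=\Pi\Phi_*^{-1}f
\]
is solved by a Neumann series, with $|y|_{2\tau,k'^2}\lesssim k'^c$. Then
\[
L\Phi\hat\mD^{-1}y=f+\Phi_*y_0+\gamma\ph_\al^*+O(k'^{-\tau})\quad\text{in }L^2,
\]
where $y_0$ is supported on $|\al'|\le k$ and $\|y_0\|_0+|\gamma|\lesssim k'^c$. By \eqref{sharp}, $v=\Phi\hat\mD^{-1}y-\mT^\sharp\Phi_*y_0$ satisfies $\|v\|_0\le k'^{C'}$ and $Lv=f+\gamma\ph_\al^*+O(k'^{C'-\tau})$. Pairing with $f$ and using the symmetry of $L$, we get
\begin{equation}\label{corank}
\|f\|_0\le k'^{C'}\big(\|Lf\|_0+|\la f,\ph_\al^*\ra|\big)\qquad\forall f\in E_{k'^2}.
\end{equation}

\emph{Step 3.} Since $\|\ph_\al\|_1\lesssim k'\|\ph_\al\|_0$, half of the mass of $\ph_\al$ lies on $O(k'^2)$ modes of frequency $O(k')$. One of them is a suitable $\chi'$.

Let $h\in E_{k'^2}$, and put $\delta=\|L_{\chi'}h\|_0+k'^{-\tau}\|h\|_0$. Since $\la Lh,\ph_\al\ra=\la h,L\ph_\al\ra$, we have $\|Lh\|_0\le k'^c\delta$. Apply \eqref{corank} to the projection on $E_{k'^2}$ of $h-\gamma\ph_\al$, where now $\gamma=\la h,\ph_\al^*\ra/(2\nu)$. This gives $\|h-\gamma\ph_\al\|_0\le k'^{C'}\delta$. As $|\la h,\chi'\ra|\le\delta$, also $|\gamma|\le k'^{C'}\delta$. This proves \eqref{Z1} for a suitable $C_1$. Finally \eqref{Z2} is contained in (G1).
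\end{proof}

\subsection{The reduced equation}

Give weight $1$ to $z$ and weight $2$ to $p'-p$. For linear forms in the three variables $(p'-p,z^2)$, let $\det_p$ be the determinant of two of them with respect to $p'$.

\begin{lemma}\label{lem:cubic}
Let $u$ be a state of a resonant zone. There are linear forms $\ell,\ell_3,\ell_1$ in $(p'-p,z^2)$ such that, up to terms of higher weight and errors $O(k^{-\tau/3})$ in the Taylor coefficients,
\[
g=z\,\ell,\qquad\rho_i(U,p')-\rho_i(u,p)=\ell_i\quad(i=3,1),\qquad\Delta=c_1\ell+c_2z^2
\]
for each basic test. The coefficient of $z^2$ in $\ell$, the numbers $c_1,c_2$, and
\[
\det(\ell_3,\ell_1,\ell),\qquad{\det}_p(\ell_3,\ell_1),\qquad{\det}_p(\ell_3,\ell)
\]
all have modulus between $K^{-C}$ and $K^C$.
\end{lemma}

\begin{proof}
Let $\al=(l,j)$ be the site that created the zone, and $\vt=\vt_j$. Since $u$ is within $k^{-\tau}$ of the centre, Lemma \ref{lem:self}(i) applies at $u$, and the functions $v_b$ of Proposition \ref{prop:new} still solve $Lv_b=\nabla b$. Here and below we neglect errors $O(K^Ck^{-\tau/2})$. By \eqref{apriori}, approximate solutions of the equations for the Taylor coefficients are close to these coefficients.

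Thus $\be=\ph/\la\ph,\chi\ra$. Put $\hat z=z/\la\ph,\chi\ra$, $I=-\hat z^2$ and $\hat p=p'-p$. Up to weight $2$,
\[
U=u+\hat z\ph+h,\qquad h=\hat z^2w-Iv_\vt-\hat p\cdot v_{\pa_p\mA}\quad\text{modulo }\ph .
\]
Likewise $\mathsf v_b=v_b$ modulo $\ph$, so $\Gamma=\Gamma_0$. Multiples of $\ph$ in $h$ do not contribute below, by Lemma \ref{lem:self}(i).

Write $Da=\pa_pa-\Gamma_0(a,\pa_p\mA)$. For $a=\rho_3,\rho_1,\pa_p\mA$, up to weight $2$,
\begin{equation}\label{obs}
a(U,p')-a(u,p)=Da\cdot\hat p+\big(a^\flat-\Gamma_0(a,\vt)\big)I .
\end{equation}
This defines $\ell_3$ and $\ell_1$. Next consider $\mathcal W(q)=\mA(U(q),p')$. Up to weight $4$, and apart from terms independent of $z$, it equals
\[
-\tfrac12\la Lh,h\ra+I\,\pa_p\vt\cdot\hat p+\tfrac{\hat z^4}{24}\la F'''[\ph,\ph,\ph],\ph\ra
=I\,D\vt\cdot\hat p+\tfrac12I^2\big(Q-\Gamma_0(\vt,\vt)\big).
\]
As Taylor polynomials, $F(U)=g\chi$ and $\be=\pa_zU$. Hence $g=\mathcal W_z$, $\la L\be,\be\ra=\mathcal W_{zz}$ and $\la\nabla a,\be\ra=\pa_za(U,p')$. In particular $g=z\ell$ with
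\[
\ell=I_{zz}\Big(D\vt\cdot\hat p+\big(Q-\Gamma_0(\vt,\vt)\big)I\Big).
\]
In the determinant of a basic test $\mathsf X$, the corner entry is $\ell+I_z^2(Q-\Gamma_0(\vt,\vt))$. By \eqref{obs} the border entries are $I_z(a^\flat-\Gamma_0(a,\vt))$, and similarly for $b$. Since $\Gamma_0$ is symmetric, up to weight $2$ we get
\[
\Delta(\mathsf X)=\Delta_0(\mathsf X)\,\ell+\Delta_0(\mathsf X^\al)\,I_z^2 .
\]
Up to factors between $k^{-c}$ and $k^c$, the six numbers in the statement are $\Delta_0(\mathsf O^\al)$, $\Delta_0(\mathsf X)$, $\Delta_0(\mathsf X^\al)$, $\Delta_0(\mathsf B^\al)$, $\Delta_0(\mathsf B)$ and $\Delta_0(\mathsf B')$. Now use \eqref{Delta0}.
\end{proof}

\section{Nash--Moser iteration and size of the exceptional set}\label{sec:NM}

The theorem follows from two propositions.

\begin{proposition}\label{prop:NM}
Let $\e$ be small, and suppose that all exits from all zones at $p$ are good. Then $F(u,p)=0$ has a smooth solution with $\|u-\e v_0\|_{s_0}\lesssim\e^2$.
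\end{proposition}

\begin{proposition}\label{prop:dim}
For $\kappa\in\mK$ outside a set of Hausdorff dimension at most $24/m$, there is $\e_0>0$ such that, for every $\e\le\e_0$, all exits from all zones are good.
\end{proposition}

\subsection{Proof of the nonlinear iteration}

\begin{lemma}\label{lem:step}
Let $u\in E_n$ be a state of level at least $n^2$, with $n\ge k$ and $\chi\in E_n$. Let $u(z)$ be a continuous path in $E_n$ with
\[
\|u(z)-u\|_0\le n^{-\Lambda_0/11},\qquad\|(I-P)F(u(z))\|_0\le n^{-\Lambda},\qquad\Lambda\ge\Lambda_0/11 .
\]
Let $\Lambda'$ be arbitrary. If $n$ is large in terms of $\Lambda,\Lambda'$, there is a continuous path $\tilde u(z)$ in $E_{n^2}$ with
\[
P\tilde u(z)=Pu(z),\qquad\|\tilde u(z)-u(z)\|_0\le n^{-0.95\Lambda},\qquad\|(I-P)F(\tilde u(z))\|_0\le n^{-\Lambda'} .
\]
\end{lemma}

\begin{proof}
With $\mT$ computed at $u$, put $h_0=0$, $f_i=(I-P)F(u(z)+h_i)$ and $h_{i+1}=h_i-\mT f_i$. Then $Ph_i=0$. By interpolation, $|f_0|_{s,n}\lesssim n^{-0.99\Lambda}$ for every $s$. Moreover
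\[
f_{i+1}=(I-P)\Big(\tilde L-\int_0^1L\big(u(z)+h_i-y\mT f_i\big)\,dy\Big)\mT f_i .
\]
By \eqref{Tn} and $\Lambda_0\gg\tau$, induction gives $|f_i|_{s,n}\lesssim n^{-0.99\Lambda-i}$ and $|h_i|_{s,n}\lesssim n^{-0.98\Lambda}$ for all $s$. Stop at some $i>\Lambda'+c$ and project on $E_{n^2}$. The projection causes an error $O(n^{-\infty})$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:NM}]
Fix an absolute constant $c_*\ge8$, so large that Remark \ref{rem:height} gives expansions to every order when $u\in E_n$ and $\lm\ge n^{c_*/8}$.

Let $\zeta=n^{-\Lambda}$, $\Lambda\ge\Lambda_0$. In a resonant zone, a \emph{bracket of scale $n$} is a continuous path $u(z)\in E_n$, parametrized by $z=\la u(z),\chi\ra$, such that
\begin{itemize}
\item its points are states of level $n^{c_*}$, with $\|(I-P)F\|_0\le\zeta$;
\item its diameter in $L^2$ is at most $\zeta^{1/11}$;
\item at its two ends $\la F,\chi\ra$ has opposite signs and modulus at least $\zeta^{1/2}$.
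\end{itemize}
In the initial zone a bracket is a single state with the first property. By \eqref{ubar}, $\bar u$ is a bracket of scale $k_0$, with $\Lambda=\Lambda_0$.

From a bracket of scale $n$ we construct one of scale between $n^2$ and $n^{8c_*}$, at distance $O(n^{-\Lambda/11})$ in $L^2$. Since $\Lambda_0\gg s_0$, the sum of all moves from scale $n$ on is at most $n^{-\Lambda_0/20}$ in $H^{s_0}$. Hence the distance to the centre stays below $k^{-\tau}$. For the same reason, a divisor with $|\al|\le n^{2c_*}$ that is found to be at least $|\al|^{-\tau}$ stays above $\frac12|\al|^{-\tau}$. The bound on $\|F\|_{s_0}$ required of a state follows by interpolation, because $\la F,\chi\ra$ vanishes, or is $O(\zeta)$, at some point of each path. We use these facts without further mention.

\emph{Step 1: refinement.} Apply Lemma \ref{lem:step} with $\Lambda'=200c_*\Lambda$. Let $\zeta_+=n^{-2\Lambda_+}$, where $\Lambda_+\in\{\Lambda,\Lambda+1\}$. In the initial zone, call the result $u_*$.

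In a resonant zone, the function $\tilde g(z)=\la F(\tilde u(z)),\chi\ra$ still has opposite signs at the ends, with modulus at least $\frac12\zeta^{1/2}$. By Lemmas \ref{lem:taylor} and \ref{lem:cubic}, near any $z_0$ it is a cubic polynomial with leading coefficient at least $K^{-C}$ in modulus, up to $O(K^C|z-z_0|^4+\zeta_+)$. So every interval of length $\zeta_+^{1/10}$ contains a point where $|\tilde g|\ge\zeta_+^{1/2}$. Hence there are two such points, at distance at most $2\zeta_+^{1/10}$, where the signs are opposite. Restrict the path to the interval between them. By Lemma \ref{lem:taylor} its diameter is at most $\zeta_+^{1/11}$. Let $u_*$ be a point of it where $\tilde g=0$.

In both cases $u_*\in E_{n^2}$ and $\|F(u_*)\|_0\le n^{-\Lambda'}$. If $|d_\al(u_*)|\ge|\al|^{-\tau}$ for $n^{c_*}<|\al|\le n^{2c_*}$, we have a bracket of scale $n^2$.

\emph{Step 2: a resonance.} Otherwise let $\al$ be a site of least size $k'$ for which this fails. By \eqref{Z2}, $k'>k^A$. So $(u_*,\al)$ is an exit, and it is good. We pass to the zone given by Proposition \ref{prop:new}, and write $k,\chi,K$ for its data. Put $\zeta=k^{-4\Lambda_+}$. Then $\|F(u_*)\|_0\le\zeta^{12}$, and $u_*$ is a state of level $k^{4c_*}$ of the new zone.

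Apply Lemma \ref{lem:step}, with $n=k^2$, to the path $u_*+z\chi$, $|z|\le\zeta^{1/10}$. We get a path in $E_{k^4}$ of diameter at most $\zeta^{1/11}$, on which $\|(I-P)F\|_0\le\zeta^{12}$. By Lemmas \ref{lem:taylor} and \ref{lem:cubic}, on this path
\[
\la F,\chi\ra=g_1z+g_2z^2+g_3z^3+O(K^Cz^4+\zeta^2),\qquad|g_2|\le K^C,\quad|g_3|\ge K^{-C}.
\]
If $|g_1|\ge\zeta^{0.22}$, the linear term dominates at $z=\pm\zeta^{0.23}$. These two points are the ends of a bracket of scale $k^4$.

Suppose that $|g_1|<\zeta^{0.22}$. We claim that $|g_2|\le K^C\zeta^{0.22}$. Then the cubic term dominates at $z=\pm\zeta^{1/10}$, and again we have a bracket.

To prove the claim, note that $L\be=g_1\chi$ and $g_2=\frac12\la F''[\be,\be],\be\ra$, up to $O(k^{-\infty})$, by \eqref{Tn}. The frequencies of $u_*$ are at most $k^{2/c_*}$. So, by Remark \ref{rem:height}, we can truncate $S$ at a much higher order, depending on $\Lambda$. We obtain $\ph^\sharp,\ph^{\sharp*}$, close to $\ph_\al,\ph_\al^*$, with $L\ph^\sharp=d^\sharp\ph^{\sharp*}+O(\zeta)$. Pair this with $\be$. Since $\be$ is close to $\ph_\al/\la\ph_\al,\chi\ra$, we find $|d^\sharp|\le k^c\zeta^{0.22}$. By \eqref{T} and \eqref{Tn}, it follows that
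\[
\ph^\sharp=\la\ph^\sharp,\chi\ra\,\be+O(K^C\zeta^{0.22}).
\]
Finally $\la F''[\ph^\sharp,\ph^\sharp],\ph^\sharp\ra=O(k^{-\infty})$ by non-stationary phase in $t$, because all its types have $n_1$ odd. The claim follows.

\emph{Step 3: convergence.} For each $\Lambda$, the construction only needs $n$ to exceed a threshold depending on $\Lambda$. For $\Lambda=\Lambda_0$ this holds because $\e$ is small. We take $\Lambda_+=\Lambda+1$ whenever $n$ is large enough to allow it, so that $\Lambda\to\infty$. The move at scale $n$ is $O(n^{8c_*s-\Lambda/11})$ in $H^s$. So the brackets converge in every $H^s$ to a function $u$, with $F(u)=0$ and $\|u-\bar u\|_{s_0}\le\e^2$.
\end{proof}

\subsection{Dimension estimate}\label{sec:dim}

We first bound the number of states. Here $p$ varies, with $\kappa\in\mK$ and $\e$ small. Fix $C_2$ so that Lemma \ref{lem:taylor} applies to states of resonant zones of size $k$ that lie in one ball of radius $k^{-C_2}$ of $L^2\times\R^2$.

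\begin{lemma}\label{lem:count}
The pairs $(u,p)$, where $u$ is a state of some resonant zone of size $k$ at $p$, are covered by $k^{3C_2+C}$ balls of radius $k^{-C_2}$.
\end{lemma}

\begin{proof}
We argue by induction on $k$. Each such state is within $k^{-\tau}$ of a state of level $k-1$ of an earlier zone, of size at most $k^{1/A}$. We sort these earlier states into groups to which Lemma \ref{lem:taylor} applies. For resonant zones we fix the size, the vector $\chi$ and a ball given by the induction hypothesis. This makes at most $k$ groups, because $A$ is large. For initial zones we have $1/\e\le k^C$, and it is enough to fix the size and a square of side $k^{-C}$ containing $p$. This makes $k^C$ groups.

Within a group, $\|u'-u\|_0\le k^C(|q|+k^{-\tau})$, and $q$ ranges over a bounded subset of $\R^3$. So $k^{3C_2+C}$ balls suffice.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:dim}]
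Give a condition in (G1) the \emph{height} $n=\max(k',|\al'|)$, and a condition in (G2) the height $n=k'$. Its threshold $\delta$ is $n^{-C_0}$ or $n^{-mC_0}$. We take $C_0$ so large that every factor $n^C$ below is at most $\delta^{-1/m}$. This is possible because $K\le n^C$ in the initial zone, and in a resonant zone every power $k^{C'}$ is at most $n$.

Let $\mathcal B_n$ be the set of $\kappa\in\mK$ for which, for some $\e$, some exit violates a condition of height $n$.

\emph{Step 1: localization.} Fix the sites, the test, and a group as in the proof of Lemma \ref{lem:count}. There are at most $n^C\delta^{-1/m}$ choices; the last factor accounts for $\mathsf t$. Divide the range of $(p,\la u,\chi\ra)$ into $O(\delta^{-3/m})$ cells of diameter $\delta^{1/m}$.

Consider a cell that contains a violating exit $u$, and form the polynomials of Section \ref{sec:inv} at $u$. Note that $(k'-1)^{-\tau}\le\delta$. By Lemma \ref{lem:taylor}, at the point $q$ of any other violating exit in the cell,
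\begin{equation}\label{three}
|f_1(q)|+|f_2(q)|+|g(q)|\le n^C\delta ,
\end{equation}
where $f_1,f_2$ are the following functions, evaluated at $(U(q),p')$.

For (G2), take $f_1=\vt_j-l\lm^{-3}$ and $f_2=\Delta$. The zone is then resonant.

For (G1), with $\al'=(l',j')$, we have $j\ne j'$ because both divisors are small. Take
\[
f_1=\frac{d_{\al'}/\sqrt{j'}-d_\al/\sqrt j}{j-j'},\qquad f_2=\frac{j'd_\al/\sqrt j-j\,d_{\al'}/\sqrt{j'}}{j-j'} .
\]
Up to constants, $f_1-\rho_3$ and $f_2-\rho_1$ are combinations of the $\rho_{1-2i}$, $i\ge1$, with coefficients $O(\min(j,j')^{-i})$.

In all cases $f_1,f_2,g$ are $O(n^C)$ in $C^4$ on the ball $|q|\le n^{-C}$.

\emph{Step 2: the initial zone.} Only (G1) can fail. The Jacobian of $(f_1,f_2)$ at $q=0$ is $\Delta(\mathsf B)+o(1)$, because $\Gamma$ is bounded. By Lemma \ref{lem:closed}, \eqref{three} forces $|q|\le n^C\delta$.

\emph{Step 3: resonant zones.} Here $\sqrt j,\sqrt{j'}\gtrsim k^{A/3}$. By Lemma \ref{lem:closed}, Lemma \ref{lem:cubic} and \eqref{key}, the derivatives of $f_1,f_2,g$ of orders $1$ to $3$ at $q=0$ are $O(K^C)$. Up to constants, terms of higher weight and errors $O(k^{-A/5})$ in the coefficients,
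\[
f_1=\ell_3,\qquad g=z\ell,\qquad f_2=\ell',\quad\text{where }\ \ell'=\begin{cases}\ell_1&\text{for (G1)},\\ c_1\ell+c_2z^2&\text{for (G2)},\end{cases}
\]
with $|c_1|,|c_2|\ge K^{-C}$. In both cases
\[
|{\det}_p(\ell_3,\ell')|\ge K^{-C},\qquad|\det(\ell_3,\ell',\ell)|\ge K^{-C}.
\]
For (G2) these two numbers are $|c_1\det_p(\ell_3,\ell)|$ and $|c_2\det_p(\ell_3,\ell)|$.

So $(f_1,f_2,z)$ are coordinates on a ball of radius $n^{-C}$. Let $p(z)$ be the curve on which $f_1,f_2$ keep their values at $q=0$. Then $\dot p(0)=O(K^Ck^{-A/5})$ and $\dddot p(0)=O(K^C)$, while $\ddot p(0)$ is determined by $\ell_3=\ell'=0$ up to $O(K^Ck^{-A/5})$. Since $g_p(0)=O(k^{-\tau/3})$, the third derivative of $g(p(z),z)$ at $0$ is
\[
g_{zzz}+3g_{pz}\cdot\ddot p+O(K^Ck^{-A/5})=6\,\frac{\det(\ell_3,\ell',\ell)}{\det_p(\ell_3,\ell')}+O(K^Ck^{-A/5}).
\]
Its modulus is at least $K^{-C}$. By the $C^4$ bound this remains true for $|z|\le n^{-C}$.

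A solution of \eqref{three} lies within $n^C\delta$ of the curve, so $|g(p(z),z)|\le n^C\delta$. By the lower bound on the third derivative, $z$ lies in a bounded number of intervals of length $n^C\delta^{1/3}$. The same then holds for $\kappa$.

\emph{Step 4: summation.} For each of the two values of $\delta$, the corresponding part of $\mathcal B_n$ is covered by $O(\delta^{-5/m})$ intervals of length $\delta^{1/4}$. The sum of their lengths to the power $24/m$ is $O(\delta^{1/m})=O(n^{-2})$. Hence $\limsup\mathcal B_n$ has Hausdorff dimension at most $24/m$.

If $\kappa\notin\limsup\mathcal B_n$, the heights of the violated conditions are bounded. But every height exceeds $k_0^A$, which tends to infinity as $\e\to0$. So no condition is violated for small $\e$.
\end{proof}

\noindent\textbf{Proof of Theorem \ref{thm:main} concluded.}
Fix $\mK$ and an integer $s$, and take $s_0\ge s$. By Propositions \ref{prop:NM} and \ref{prop:dim}, the set of $\kappa\in\mK$ for which the conclusion fails with this $s$ has dimension at most $24/m$. This set does not depend on $m$, so it has dimension zero. Let $\mathcal N$ be the union of these sets, over $s$ and over the countably many $\mK$ of Lemma \ref{lem:K}, together with the set that the $\mK$ do not cover. \qed

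\end{document}
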